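\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\M}{\mathbf M}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}

\title[Optimal isoperimetric inequalities in Alexandrov spaces]
{Optimal isoperimetric inequalities in Alexandrov spaces in every codimension and their applications}
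\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Almgren's optimal isoperimetric inequality, for cycles of every dimension and codimension, in finite dimensional Alexandrov spaces with a lower curvature bound. The main step is a Heintze--Karcher inequality in which both the cycle and the ambient space may be singular. As applications, we obtain sharp area bounds for solutions of the Plateau problem and the sharp threshold for the H\"older exponent of minimal discs.
\end{abstract}

\maketitle

\section{Introduction}

Mitsuishi and Yamaguchi \cite{MY} proved that Alexandrov spaces are locally Lipschitz contractible. They deduced that every contractible rectifiable Jordan curve bounds a disc of finite area, so that the existence theorem of Mese and Zulkowski \cite{MZ} for the Plateau problem applies to it. The basic quantitative question is how large the least area can be, for curves and for cycles of higher dimension. The uniform contractibility theorem of \cite{FMY} and a theorem of Wenger \cite{W} give a bound of Euclidean type with an unspecified constant. In Euclidean space, the exact answer is Almgren's theorem \cite{Al}: round spheres are the hardest cycles to fill. In this paper we find the exact answer under a lower curvature bound.

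Throughout, $X$ is a complete Alexandrov space of dimension $n\ge2$ and curvature $\ge\kappa$, possibly with boundary, and $1\le k\le n-1$. We write $\vol$ for the $n$-dimensional Hausdorff measure and $U(A,r)$ for the open $r$-neighborhood of $A$. The volumes of the unit $k$-ball and the unit $k$-sphere are denoted by $\omega_k$ and $\sigma_k$.

\begin{definition}
A {\it $k$-cycle} is a compactly supported integral $k$-current $T$ in the sense of \cite{AK1} with $\partial T=0$. Its mass is $\M(T)$, and $\Fill(T)$ is the infimum of $\M(W)$ over compactly supported integral currents $W$ with $\partial W=T$.

A {\it loop} is a Lipschitz map $T:S^1\to X$. For a loop, $\M(T)$ is its length, $\spt T$ is its image, and $\Fill(T)$ is the infimum of the areas of Lipschitz discs extending it.
\end{definition}

When $k=1$, the next three theorems hold both for $1$-cycles and for loops. Our main result is the following.

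\begin{theorem}\label{thm:zero}
Suppose that $X$ has curvature $\ge0$ and that
\[
\theta:=\lim_{R\to\infty}\frac{\vol U(p,R)}{\omega_nR^n}>0 .
\]
Then every $k$-cycle $T$ in $X$ satisfies
\begin{equation}\label{eq:main}
\Fill(T)\le\frac{\M(T)^{(k+1)/k}}{(k+1)\,(\theta\sigma_k)^{1/k}} .
\end{equation}
\end{theorem}

In positive curvature we obtain a L\'evy--Gromov inequality in every codimension.

\begin{theorem}\label{thm:one}
Suppose that $X$ has curvature $\ge1$, and put $\theta=\vol X/\sigma_n$. If a $k$-cycle $T$ has mass $\theta\sigma_k\sin^k\rho$ with $0\le\rho<\pi/2$, then
\[
\Fill(T)\le\theta\sigma_k\int_0^\rho\sin^kt\,dt .
\]
In particular, a $k$-cycle which does not bound has mass at least $\theta\sigma_k$.
\end{theorem}

There is also a local statement, valid in every Alexandrov space. Let $\Theta(p)=\lim_{r\to0}\vol U(p,r)/\omega_nr^n\in(0,1]$ be the volume density at $p$.

\begin{theorem}\label{thm:local}
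Let $p\in X$ and $0<\theta<\Theta(p)$. There are a compact convex neighborhood $D$ of $p$ and $\delta>0$ such that \eqref{eq:main} holds, with fillings in $D$, for every $k$-cycle in $D$ of mass at most $\delta$.
\end{theorem}

The inequalities of Theorems \ref{thm:zero} and \ref{thm:one} are attained for every $n$, $k$ and $\theta\in(0,1]$; see Section \ref{sec:sharp}. We do not classify the equality cases.

Let us compare with earlier work. For $k=n-1$, sharp isoperimetric inequalities are known under a synthetic lower Ricci bound, by Cavalletti and Mondino \cite{CM} and by Balogh and Krist\'aly \cite{BK}. They concern sets and their boundaries and do not apply in higher codimension. For smooth manifolds of nonnegative sectional curvature, Brendle \cite{Br} proved the sharp inequality for minimal submanifolds of codimension at most two. Gromov \cite[\S3]{G} explained how Almgren's argument, combined with the tube estimate of Heintze and Karcher \cite{HK}, applies in any codimension to smooth manifolds with a lower sectional curvature bound, and we do not claim that case as new. For upper curvature bounds, see Schulze \cite{S}.

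We follow Almgren's strategy. If a cycle is too hard to fill, then there is a cycle whose mean curvature is too small for its mass, and this is excluded by estimating the volume of its tubular neighborhoods. The known proofs of the last step use the mean curvature vector, the second fundamental form and Jacobi fields. These are not available in an Alexandrov space, where the singular set may be dense and may contain the whole cycle. Our main work is to prove the tube estimate without them.

\begin{definition}\label{def:min}
For $U\subset X$ and $k$-cycles $T,T'$, let $\F_U(T,T')$ be the infimum of $\M(W)$ over integral currents $W$ with compact support in $U$ and $\partial W=T-T'$. For loops, let it be the infimum of the areas of Lipschitz homotopies in $U$ from $T$ to $T'$. Given $\lambda>0$, we call $T$ {\it $\lambda$-minimizing} if $\M(T)>0$ and there are a neighborhood $U$ of $\spt T$ and $\delta>0$ such that
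\[
\M(T)\le\M(T')+\lambda\F_U(T,T')\qquad\text{whenever }\F_U(T,T')<\delta .
\]
\end{definition}

Let $\sn$ be the solution of $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and let $\cs=\sn'$. Fix $e\in S^{n-k-1}$ and put
\[
V(\lambda,R)=\int_0^R\!\int_{S^{n-k-1}}\Big(\cs r+\frac\lambda k\langle e,\nu\rangle\sn r\Big)_+^k\,\sn^{n-k-1}r\,d\nu\,dr .
\]

\begin{theorem}\label{thm:HK}
Let $T$ be a $\lambda$-minimizing $k$-cycle with $k\ge2$, or a $\lambda$-minimizing loop with $k=1$. For every $R>0$, with $R\le\pi/\sqrt\kappa$ if $\kappa>0$,
\[
\vol U(\spt T,R)\le V(\lambda,R)\,\M(T).
\]
\end{theorem}

For hypersurfaces in metric measure spaces, an inequality of this type is due to Ketterer \cite{Ke}.

\subsection{Application: the Plateau problem}

The first application bounds solutions of the Plateau problem from above and from below.

\begin{corollary}\label{cor:plateau}
Let $X$ and $\theta$ be as in Theorem \ref{thm:zero}. Every $k$-cycle $T$ bounds a mass minimizing integral current $W$, whose mass is at most the right hand side of \eqref{eq:main}. If $p\in\spt W$ and $U(p,r)$ misses $\spt T$, then
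\[
\|W\|(U(p,r))\ge\theta\,\omega_{k+1}r^{k+1}.
\]
\end{corollary}

By a {\it minimal disc} we mean a continuous, weakly conformal Sobolev map from the open unit disc to $X$ which minimizes area among Sobolev maps with the same trace. Such maps are known to be H\"older continuous with some exponent \cite{MZ}, \cite{LW}. We determine the threshold for this exponent.

\begin{corollary}\label{cor:holder}
Let $u$ be a minimal disc in an Alexandrov space. Near each point $z$ of the open disc, $u$ is $\alpha$-H\"older continuous for every $\alpha<\Theta(u(z))$. In general this fails for $\alpha>\Theta(u(z))$.
\end{corollary}

\subsection{Application: collapsed spaces}

The constants in \cite{FMY} depend on a lower volume bound. For fillings, Theorem \ref{thm:HK} makes the dependence on the volume explicit.

\begin{corollary}\label{cor:collapse}
There is $c(n,R)>0$ with the following property. Suppose that $X$ has curvature $\ge-1$ and diameter $<R$, and put $\theta=c(n,R)\vol X$. Then every $k$-cycle or loop of mass at most $\theta\sigma_k$ bounds and satisfies \eqref{eq:main}.
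\end{corollary}

\vspace{.5em}
\noindent
{\bf Organization}.
Section \ref{sec:prelim} collects the facts we need on gradient flows and currents. In Section \ref{sec:HK}, we deform a cycle by gradient flows of averaged distance functions and prove Theorem \ref{thm:HK}. Theorems \ref{thm:zero}--\ref{thm:local} are deduced in Section \ref{sec:iso}, and the corollaries in Section \ref{sec:appl}. Section \ref{sec:sharp} contains the examples which show optimality.

\section{Preliminaries}\label{sec:prelim}

For the facts on Alexandrov spaces recalled here, see \cite{BGP}, \cite{AKP} and \cite{Pet}. We write $|xy|$ for distance and $dy$ for $d\vol(y)$. The tangent cone and the space of directions at $x$ are $T_xX$ and $\Sigma_x$.

\subsection{Distance functions and gradient flows}

For $y\in X$ put
\[
f_y(x)=\int_0^{|xy|}\sn r\,dr .
\]
Along every unit speed geodesic $\gamma$, we have, in the sense of distributions,
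\begin{equation}\label{eq:concave}
(f_y\circ\gamma)''\le\cs|y\gamma| .
\end{equation}
Fix $x$. Almost every $y$ is joined to $x$ by a unique geodesic. If $\xi_{xy}\in\Sigma_x$ is its direction, then
\begin{equation}\label{eq:df}
d_xf_y(u)=-\sn|xy|\,\langle\xi_{xy},u\rangle\qquad(u\in T_xX).
\end{equation}
The logarithm map into the $\kappa$-cone over $\Sigma_x$ does not decrease distances. Hence, for Borel functions $\varphi\ge0$,
\begin{equation}\label{eq:polar}
\int_{U(x,R)}\varphi(|xy|,\xi_{xy})\,dy\le\int_0^R\!\int_{\Sigma_x}\varphi(r,\xi)\sn^{n-1}r\,d\xi\,dr .
\end{equation}
In the same way, if $\Lambda$ is the $m$-dimensional link of a nonnegatively curved cone and $\nu_0\in\Lambda$, then
\begin{equation}\label{eq:link}
\int_\Lambda\varphi(\langle\nu_0,\nu\rangle)\,d\nu\le\int_{S^m}\varphi(\langle e,\nu\rangle)\,d\nu .
\end{equation}
This includes the case $m=0$, where $\Lambda$ is one point or two opposite points.

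A locally Lipschitz semiconcave function $F$ has a gradient, which satisfies $\langle\nabla_xF,u\rangle\ge d_xF(u)$ and $|\nabla_xF|=\max_{|u|\le1}d_xF(u)$. The function $|\nabla F|$ is lower semicontinuous. From each point there starts a unique gradient curve. If $F$ is $C$-concave, then its flow at time $t$ is $e^{Ct}$-Lipschitz. In particular, the speed of a gradient curve at time $t$ is at most $e^{Ct}$ times its initial speed.

\begin{lemma}\label{lem:foot}
Let $K\subset X$ be compact and nonempty. For almost every $y\in X-K$, there are $x_0\in K$ and $c>0$ such that
\begin{equation}\label{eq:quad}
f_y(x)\ge f_y(x_0)+c\,|xx_0|^2\qquad\text{for all }x\in K .
\end{equation}
\end{lemma}

We call $x_0$ the {\it foot} of $y$.

\begin{proof}
Let $d_K$ be the distance from $K$, and let $A$ be the $\sigma$-compact set of interior points of shortest paths from $K$. These paths are gradient curves of $d_K$. Hence, for $0<r_1<r_2$, the flow at time $t$ maps $A\cap\{r_1<d_K<r_2\}$ onto a set containing $\{r_1+t<d_K<r_2\}$. Since $d_K$ is $C$-concave on $\{d_K>r_1\}$ for some $C$,
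\[
\vol\{r_1+t<d_K<r_2\}\le e^{nCt}\vol\big(A\cap\{r_1<d_K<r_2\}\big).
\]
Letting $t\to0$ shows that $A$ has full measure in $X-K$.

Let $y\in A$ lie at distance $r$ from $x_0\in K$ on a shortest path from $K$ to a point $y'$, of length $l>r$. For $x\in K$ we have $|xy'|\ge l$. Rescale so that the curvature is $\ge-1$. Triangle comparison gives
\begin{align*}
\cosh|xy|&\ge\frac{\sinh(l-r)\cosh|xx_0|+\sinh r\cosh l}{\sinh l}\\
&=\cosh r+\frac{\sinh(l-r)}{\sinh l}\,(\cosh|xx_0|-1).
\end{align*}
Thus $|xy|\ge|x_0y|+c'|xx_0|^2$ on $K$ for some $c'>0$. Since $\sn|x_0y|>0$, this implies \eqref{eq:quad}.
\end{proof}

\subsection{Convex sets and Lipschitz contractions}

A compact convex set $D\subset X$ will be called a {\it convex retract} if there is a $1$-Lipschitz retraction of a neighborhood of $D$ onto $D$. A compact superlevel set of a concave function, at a level below the maximum, is a convex retract by Sharafutdinov's construction \cite[\S6]{Per}, \cite[\S2.3]{Pet}. We use three examples.
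\begin{itemize}
\item If $X$ is compact, it is itself a convex retract.
\item If $X$ is noncompact and nonnegatively curved, it is exhausted by convex retracts defined by its Busemann function. Their retractions are defined on all of $X$.
\item Every point $p$ is the maximum point of a strictly concave function defined near $p$ \cite[\S7]{Pet}. Thus $p$ has arbitrarily small neighborhoods which are convex retracts, and each of them is a $1$-Lipschitz retract of the larger ones.
\end{itemize}

We need the following uniform version of the main theorem of \cite{MY}.

\begin{theorem}[{\cite[Theorem 3.1]{FMY}}]\label{thm:FMY}
For a compact Alexandrov space $D$, there are $C,r_0>0$ such that every ball of radius $r<r_0$ is contracted to a point in $D$ by a homotopy $H$ with
\[
|H(x,t)H(x',t')|\le C\,(|xx'|+r|t-t'|).
\]
\end{theorem}

\begin{lemma}\label{lem:rough}
Every point of $X$ has arbitrarily small compact neighborhoods $D$ with the following property. There is $C$ such that, for $1\le j\le n-1$, every $j$-cycle $S$ in $D$ bounds an integral current in $D$ of mass at most $C\M(S)^{(j+1)/j}$.
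\end{lemma}

\begin{proof}
Take neighborhoods $D\subset D_0$ as in the third example, with $\diam D$ less than the constant $r_0$ of $D_0$. We contract the support of $S$ in $D_0$ and then retract to $D$. This gives a filling in $D$ of mass at most $C\diam(\spt S)\M(S)$. By \cite[Theorem 1.2]{W}, in a complete geodesic space these cone inequalities in dimensions $1,\dots,j$ imply the asserted inequality in dimension $j$.
\end{proof}

\subsection{Integral currents}\label{sec:currents}

We refer to \cite{AK1}, \cite{AK2} and \cite{Ki}. A Lipschitz map from a subset of a Euclidean space to $X$ has a metric differential at almost every point. Blowing up at a density point where it exists, we obtain an isometric embedding of the associated normed space into a tangent cone of $X$, taking the origin to the vertex. Triangle comparison forces the parallelogram law, so the norm is Euclidean (cf. \cite[\S11]{LW}). By the splitting theorem, the image is a Euclidean factor of the cone.

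Let $T$ be an integral $k$-current. Its mass measure $\mu=\|T\|$ is therefore $\mathcal H^k$ on a countably rectifiable set, multiplied by an integer multiplicity. At $\mu$-almost every point there is a Euclidean tangent plane. A Lipschitz function $g$ has a tangential gradient $\nabla^Tg$ almost everywhere. For a Lipschitz map $\varphi$ into $X$, the area formula gives $\M(\varphi_\#T)\le\int\Jac\varphi\,d\mu$. We also use the following facts.

\begin{itemize}
\item[(a)] If $g_j\to g$ uniformly with bounded Lipschitz constants, then $\nabla^Tg_j\to\nabla^Tg$ weakly$^*$ in $L^\infty(\mu)$. This is checked in bi-Lipschitz charts.

\item[(b)] Let $\partial T=0$ and let $f$ be Lipschitz. For almost every $c$, the current $T\res\{f\le c\}$ is integral. By the coarea formula,
\[
f_\#(|\nabla^Tf|\,\mu)=P(c)\,dc,\qquad P(c):=\M\big(\partial(T\res\{f\le c\})\big).
\]

\item[(c)] If $\Pi$ is compact, then $\mu(U(x,r)-\Pi)=o(r^k)$ for $\mu$-almost every $x\in\Pi$.

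\item[(d)] For each $\eta\in(0,1)$, the measure $\mu$ is concentrated on countably many compact sets $\Pi$, each admitting a $1$-Lipschitz map $\psi:X\to\R^k$ with $|\psi(x)-\psi(x')|\ge\eta|xx'|$ on $\Pi$.
\end{itemize}

To obtain (d), we may assume $\kappa<0$. By \cite[Lemma 4]{Ki}, almost all of $\mu$ is covered by small compact sets which are bi-Lipschitz to subsets of $\R^k$, with constants as close to $1$ as we wish. Each such set has a $1$-Lipschitz, almost isometric embedding into the hyperbolic $k$-space of curvature $\kappa$. By \cite{LS}, a $1$-Lipschitz map from a subset of a space of curvature $\ge\kappa$ to this target has a $1$-Lipschitz extension. We compose the extension with the logarithm map of the hyperbolic space at a point of the small image. This map is $1$-Lipschitz, and is almost isometric near that point.

\section{Proof of Theorem \ref{thm:HK}}\label{sec:HK}

Let $T$, $\lambda$ and $R$ be as in the theorem, and put $K=\spt T$. If $k\ge2$, let $Z=K$ and $\mu=\|T\|$, and let $\iota:Z\to X$ be the inclusion. If $k=1$, let $Z$ be a circle of length $\M(T)$ with its length measure $\mu$, and let $\iota$ be the arclength parametrization of $T$. This reparametrization is harmless, since it is achieved by a Lipschitz homotopy of zero area. In both cases $\iota$ is $1$-Lipschitz and $\mu(Z)=\M(T)$. We regard $f_y$ also as a function on $Z$. We fix a closed ball $Y$ containing $U(K,R)$.

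The plan is as follows. We construct a function $h\ge0$ on $Z\times Y$ such that $kh(\cdot,y)$ bounds the Laplacian of $f_y$ along $T$. We then estimate the integral of $h^kL_\eps(|\nabla^Tf_y|)$ in two ways, where
\[
L_\eps(t)=\frac{(\eps^2+t^2)^{-k/2}}{\sigma_{k-1}\log(1/\eps)},\qquad0<\eps\le\tfrac12 .
\]
Integration in $y$ gives an upper bound, and integration in $z$ gives a lower bound. The kernel is an approximate identity on bounded subsets of $\R^k$:
\begin{equation}\label{eq:kernel}
\lim_{\eps\to0}\sigma_{k-1}\int_0^qL_\eps(t)\,t^{k-1}dt=1\qquad\text{for every }q>0 .
\end{equation}

\subsection{First variation}

For a nonnegative $b\in L^1(Y)$, let $F_b=\int_Yb(y)f_y\,dy$. This function is locally Lipschitz and semiconcave. For $z\in Z$ and $x=\iota(z)$, put
\[
G(z,b)=k\int_Yb(y)\cs|xy|\,dy+\lambda|\nabla_xF_b| .
\]
By \eqref{eq:df} and dominated convergence,
\begin{equation}\label{eq:G}
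G(z,b)=k\max_{u\in T_xX,\,|u|\le1}\int_Yb(y)\Big(\cs|xy|-\frac\lambda k\langle\xi_{xy},u\rangle\sn|xy|\Big)dy .
\end{equation}
The function $G$ is lower semicontinuous in $z$, and uniformly Lipschitz in $b$ for the $L^1$-norm. In particular it is Borel.

\begin{proposition}\label{prop:first}
For every Lipschitz function $a\ge0$ on $Z\times Y$,
\[
\Delta(a):=-\int_Y\!\int_Z\langle\nabla^Ta(\cdot,y),\nabla^Tf_y\rangle\,d\mu\,dy\ \le\ \int_ZG(z,a(z,\cdot))\,d\mu(z).
\]
\end{proposition}

\begin{proof}
We move each point of $Z$ by its own gradient flow. Put $F^z=F_{a(z,\cdot)}$, and let $t\mapsto\iota_t(z)$ be the gradient curve of $F^z$ starting at $\iota(z)$. We consider only small $t$. Constants $C$ are independent of $t$ and of points of $Z$.

Fix $z,z'\in Z$ at distance $d$. Put $x=\iota_t(z)$, $x'=\iota_t(z')$ and $\ell(t)=|xx'|$. Choose a geodesic from $x$ to $x'$, with initial direction $\xi$. Let $\beta$ be the maximum of $\int_Ya(z,y)\cs|y\,\cdot\,|\,dy$ on this geodesic, and define $\beta'$ likewise using $z'$. By \eqref{eq:concave},
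\[
\ell\,\langle\nabla_xF^z,\xi\rangle\ge\ell\,d_xF^z(\xi)\ge F^z(x')-F^z(x)-\beta\ell^2/2 .
\]
We add the corresponding inequality at $x'$ and use the first variation inequality for distance. For almost every $t$ this gives
\begin{equation}\label{eq:two}
(\ell^2)'\le(\beta+\beta')\ell^2+2I(t),
\end{equation}
where
\[
I(t)=\int_Y\big(a(z,y)-a(z',y)\big)\big(f_y(\iota_t(z))-f_y(\iota_t(z'))\big)\,dy .
\]
Since $|I|\le Cd\ell$ and $\ell(0)\le d$, we obtain $\ell(t)\le(1+Ct)d$. Thus $\iota_t$ is $(1+Ct)$-Lipschitz, and $(z,t)\mapsto\iota_t(z)$ is a Lipschitz homotopy. Let $T_t$ be the image of $T$ at time $t$. The Jacobian of the homotopy up to time $t$ is at most $(1+Ct)|\nabla_{\iota(z)}F^z|$. Hence, with $U$ as in Definition \ref{def:min},
\begin{equation}\label{eq:swept}
\F_U(T,T_t)\le(t+Ct^2)\int_Z|\nabla_{\iota(z)}F^z|\,d\mu(z).
\end{equation}

Next we estimate $\M(T_t)$. Put $\beta_0(z)=\int_Ya(z,y)\cs|y\iota(z)|\,dy$. Then $|\beta+\beta'-2\beta_0(z)|\le C(t+d)$. Integrating \eqref{eq:two} with the factor $e^{-2\beta_0(z)t}$, we get
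\[
\ell(t)^2\le(1+2\beta_0(z)t)\,d^2+2\int_0^tI(\tau)\,d\tau+Ct(t+d)\,d^2 .
\]
Fix $t$. By Fubini's theorem, at almost every $z$ the functions $a(\cdot,y)$ and $f_y\circ\iota_\tau$ are tangentially differentiable for almost every $(y,\tau)$. We divide by $d^2$, let $z'\to z$ along each vector $v_i$ of an orthonormal basis of the tangent plane, and sum. Dominated convergence gives $\sum_i|d\iota_t(v_i)|^2\le k+2B_t(z)$, where
\[
B_t=kt\beta_0+\int_0^t\!\int_Y\langle\nabla^Ta(\cdot,y),\nabla^T(f_y\circ\iota_\tau)\rangle\,dy\,d\tau+Ct^2 .
\]
Since $|B_t|\le Ct$, the inequality of arithmetic and geometric means yields
\[
\Jac\iota_t\le(1+2B_t/k)^{k/2}\le1+B_t+Ct^2 .
\]
We integrate over $Z$ and apply fact (a) to $f_y\circ\iota_\tau$ as $\tau\to0$. The result is
\[
\M(T_t)\le\M(T)+t\Big(k\int_Z\beta_0\,d\mu-\Delta(a)\Big)+o(t).
\]
Together with \eqref{eq:swept} and $\M(T)\le\M(T_t)+\lambda\F_U(T,T_t)$, this proves the proposition.
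\end{proof}

\begin{lemma}\label{lem:h}
There is a bounded Borel function $h\ge0$ on $Z\times Y$ with the following properties.
\begin{itemize}
\item[(1)] For almost every $y\in Y$, all Lipschitz functions $\chi\ge0$ on $Z$ satisfy
\begin{equation}\label{eq:laplace}
-\int_Z\langle\nabla^T\chi,\nabla^Tf_y\rangle\,d\mu\le k\int_Z\chi\,h(\cdot,y)\,d\mu .
\end{equation}
\item[(2)] If $a\ge0$ is a bounded Borel function which vanishes on $\{h=0\}$, then
\[
k\iint ah\,dy\,d\mu\le\int_ZG(z,a(z,\cdot))\,d\mu(z).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:first}, for some $C$ the linear functional $a\mapsto C\iint a\,dy\,d\mu-\Delta(a)$ is nonnegative on nonnegative Lipschitz functions. Since $Z\times Y$ is compact, $\Delta$ is a finite signed measure with $\Delta\le C\mu\otimes\vol$. Write its positive part as $kh\,\mu\otimes\vol$. By the Hahn decomposition, we may choose $h$ so that the negative part is concentrated on $\{h=0\}$.

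To prove (2), approximate $a$ in $L^1(|\Delta|+\mu\otimes\vol)$ by nonnegative Lipschitz functions and pass to the limit in Proposition \ref{prop:first}.

For a fixed $\chi$, testing $\Delta\le kh\,\mu\otimes\vol$ with products $\chi(z)b(y)$ gives \eqref{eq:laplace} for almost every $y$. For each integer $j$, we apply this to a countable uniformly dense set of nonnegative $j$-Lipschitz functions. Then (1) follows from fact (a).
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:fiber}
There are $C$ and numbers $V_\eps\to V(\lambda,R)$ as $\eps\to0$ such that the following holds for almost every $z\in Z$. Put $x=\iota(z)$ and $L_\eps=L_\eps(|\nabla^Tf_y|(z))$. Then $\int_{U(x,R)}L_\eps\,dy\le C$, and for all $u\in T_xX$ with $|u|\le1$,
\[
\int_{U(x,R)}\Big(\cs|xy|-\frac\lambda k\langle\xi_{xy},u\rangle\sn|xy|\Big)_+^kL_\eps\,dy\le V_\eps .
\]
\end{lemma}

\begin{proof}
As explained in Section \ref{sec:currents}, for almost every $z$ a blow-up of $\iota$ identifies the tangent plane with the first factor of a splitting $T_xX=\R^k\times N$. Let $\Lambda$ be the link of the cone $N$. Write $\xi\in\Sigma_x$ as $(v\sin\phi,\nu\cos\phi)$, with $v\in S^{k-1}$, $\nu\in\Lambda$ and $\phi\in[0,\pi/2]$. Then
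\[
d\xi=\sin^{k-1}\phi\,\cos^{n-k-1}\phi\,d\phi\,dv\,d\nu .
\]
By Fubini's theorem, we may assume that $f_y$ is tangentially differentiable at $z$ for almost every $y$. Its tangential differential is then the restriction of $d_xf_y$ to $\R^k$. By \eqref{eq:df},
\[
|\nabla^Tf_y|(z)=\sn|xy|\,\sin\phi(\xi_{xy}).
\]

For $0<r<R$, consider the measure
\[
d\pi_{\eps,r}(\phi)=\sigma_{k-1}\sn^kr\;L_\eps(\sn r\sin\phi)\sin^{k-1}\phi\,d\phi
\]
on $[0,\pi/2]$. Its total mass is bounded independently of $\eps$ and $r$. On $[0,\pi/4]$ this follows by substituting $t=\sn r\sin\phi$, and on $[\pi/4,\pi/2]$ it follows from the boundedness of $t^kL_\eps(t)$. For fixed $r$, it converges to the unit mass at $0$ as $\eps\to0$, by \eqref{eq:kernel}. The first assertion now follows from \eqref{eq:polar}.

For the second assertion, put
\[
S(r,s)=\int_{S^{n-k-1}}\Big(\cs r+s\,\frac\lambda k\langle e,\nu\rangle\sn r\Big)_+^k\,d\nu .
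\]
This function is even and convex in $s$, hence nondecreasing for $s\ge0$. If $u_N$ is the component of $u$ in $N$, then \eqref{eq:link} gives
\[
\int_\Lambda\Big(\cs r-\frac\lambda k\langle\nu,u_N\rangle\sn r\Big)_+^k\,d\nu\le S(r,|u_N|)\le S(r,1).
\]
Moreover, $|\langle\xi,u\rangle-\langle\nu,u_N\rangle|\le\phi$, and $\Lambda$ has volume at most $\sigma_{n-k-1}$. By \eqref{eq:polar}, the integral in the statement is therefore at most
\[
V_\eps:=\int_0^R\!\int\big(S(r,1)+C\phi\big)\,d\pi_{\eps,r}(\phi)\,\sn^{n-k-1}r\,dr ,
\]
where $C$ is independent of $z$ and $u$. By dominated convergence, $V_\eps\to V(\lambda,R)$.
\end{proof}

Define a bounded Borel function on $Z\times Y$ by
\[
J_\eps(z,y)=h(z,y)^k\,L_\eps(|\nabla^Tf_y|(z))\,1_{\{|\iota(z)y|<R\}} .
\]

\begin{proposition}\label{prop:upper}
We have $\iint J_\eps\,dy\,d\mu\le V_\eps\M(T)$. Moreover, $\int_YJ_\eps(z,y)\,dy\le C$ for almost every $z$, with $C$ independent of $z$ and $\eps$.
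\end{proposition}

\begin{proof}
The second statement follows from Lemma \ref{lem:fiber} and the boundedness of $h$. For the first, let $a=J_\eps/h$ where $h>0$, and $a=0$ elsewhere. Young's inequality gives $kh^{k-1}w\le(k-1)h^k+w_+^k$ for all real $w$. Hence, by \eqref{eq:G} and Lemma \ref{lem:fiber},
\[
G(z,a(z,\cdot))\le(k-1)\int_YJ_\eps(z,y)\,dy+V_\eps
\]
for almost every $z$. Lemma \ref{lem:h} (2) now gives
\[
k\iint J_\eps\le(k-1)\iint J_\eps+V_\eps\M(T).\qedhere
\]
\end{proof}

\subsection{The lower bound}

It remains to prove the following.

\begin{proposition}\label{prop:lower}
For almost every $y\in U(K,R)$,
\[
\liminf_{\eps\to0}\int_ZJ_\eps(z,y)\,d\mu(z)\ge1 .
\]
\end{proposition}

For smooth $T$ and $X$, this would follow by applying the area formula to $\nabla^Tf_y$ near the foot of $y$, as in Alexandrov's maximum principle. We replace that argument by a comparison of sublevel sets with Euclidean balls, in the manner of Talenti \cite{T}.

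Call $y\in U(K,R)-K$ {\it good} if it satisfies \eqref{eq:quad} and \eqref{eq:laplace}. Almost every point of $U(K,R)-K$ is good. For a good point $y$ with foot $x_0$, we write $f=f_y|_Z$, $h=h(\cdot,y)$ and $c_0=\min f$. By \eqref{eq:quad}, the set $\iota(\{f\le c\})$ shrinks to $x_0$ as $c\downarrow c_0$. In particular, it eventually lies in $U(y,R)$.

\begin{proof}[Proof of Proposition \ref{prop:lower} for $k=1$]
Since $n\ge2$, the set $K$ has zero volume. Let $y$ be good. The loop is not constant, so neither is $f$. For $c$ close to $c_0$, the component of $\{f<c\}$ containing a minimum point is a proper arc. On this arc, $f'$ is negative on a set of positive measure before the minimum point, and positive on a set of positive measure after it.

By \eqref{eq:laplace}, $f''\le h$ in the sense of distributions. If $\Lambda_\eps$ is a primitive of $L_\eps$ on $\R$, mollification gives $(\Lambda_\eps\circ f')'\le L_\eps(f')\,h$. Integrating on the arc, we obtain
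\[
\int_ZJ_\eps\,d\mu\ge\int_{-q}^qL_\eps(t)\,dt
\]
for some $q>0$ independent of $\eps$. Now apply \eqref{eq:kernel}.
\end{proof}

From now on, let $k\ge2$. For $\alpha>0$, we call a Borel set $E\subset K$ {\it $\alpha$-isoperimetric} if $T\res E$ is an integral current and
\[
\M(\partial(T\res E))\ge k(\alpha\omega_k)^{1/k}\mu(E)^{(k-1)/k}.
\]
The value $\alpha=1$ corresponds to the isoperimetric inequality of $\R^k$.

\begin{lemma}\label{lem:alpha0}
There are $\alpha_0,r_0>0$ such that every Borel set $E\subset K$ of diameter at most $r_0$, for which $T\res E$ is integral, is $\alpha_0$-isoperimetric. Moreover, $\vol K=0$.
\end{lemma}

\begin{proof}
Let $U$ be as in Definition \ref{def:min}. Cover $K$ by the interiors of finitely many sets $D\subset U$ given by Lemma \ref{lem:rough}. If $r_0$ is small, then $E$ lies in one of them. Since $\mu$ has no atoms, $\mu(E)$ is then also uniformly small. We may assume $\mu(E)>0$.

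Fill $\partial(T\res E)$ in $D$ by a current $S$ with $\M(S)\le C\M(\partial(T\res E))^{k/(k-1)}$. Suppose that $\M(S)\le\mu(E)/2$. Then $T'=T-T\res E+S$ satisfies
\[
\M(T')\le\M(T)-\mu(E)/2,\qquad\F_U(T,T')\le C(2\mu(E))^{(k+1)/k}.
\]
For small $\mu(E)$, this contradicts Definition \ref{def:min}. Hence $\M(S)>\mu(E)/2$, which proves the first assertion.

For $x\in K$, the function $m(r)=\mu(U(x,r))$ is positive. By the first assertion and fact (b), it satisfies $m'\ge k(\alpha_0\omega_k)^{1/k}m^{(k-1)/k}$ for almost every $r<r_0/2$. Thus $m(r)\ge\alpha_0\omega_kr^k$ for these $r$. It follows that $\mathcal H^k(K)<\infty$, so $\vol K=0$.
\end{proof}

\begin{lemma}\label{lem:symm}
Let $y$ be good. Suppose that $\{f\le c\}$ is $\alpha$-isoperimetric for almost every $c>c_0$ close to $c_0$. Then:
\begin{itemize}
\item[(1)] there is $\gamma>0$ with $\mu\{f\le c\}\ge\gamma(c-c_0)^{k/2}$ for $c>c_0$ close to $c_0$;
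\item[(2)] $\liminf_{\eps\to0}\int_OJ_\eps(z,y)\,d\mu(z)\ge\alpha$ for every neighborhood $O$ of $x_0$ in $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $c_1>c_0$ so that the hypothesis holds on $(c_0,c_1]$ and $\{f\le c_1\}\subset O\cap U(y,R)$. Put $m(c)=\mu\{f\le c\}$, which is positive for $c>c_0$, and let $P(c)$ be as in fact (b). By that fact, $f_\#(|\nabla^Tf|^2\mu)=Q(c)\,dc$ for some function $Q$. For almost every $c\in(c_0,c_1)$ we have
\begin{equation}\label{eq:three}
P^2\le Q\,m',\qquad Q(c)\le k\int_{\{f\le c\}}h\,d\mu,\qquad P\ge k(\alpha\omega_k)^{1/k}m^{(k-1)/k}.
\end{equation}
The first inequality follows from the Cauchy--Schwarz inequality on $\{c<f\le c+\tau\}$ as $\tau\to0$. The second follows from \eqref{eq:laplace} with $\chi=\min\{1,(c+\tau-f)_+/\tau\}$. The third is the hypothesis.

Since $h$ is bounded, \eqref{eq:three} shows that $(m^{2/k})'$ is bounded below by a positive constant almost everywhere. As $m$ is nondecreasing, (1) follows.

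To prove (2), define $r_1$ by $m(c_1)=\alpha\omega_kr_1^k$, and put
\[
c(r)=\min\{c\mid m(c)\ge\alpha\omega_kr^k\},\qquad0<r\le r_1 .
\]
This map pushes $\alpha\sigma_{k-1}r^{k-1}dr$ forward to the restriction of $f_\#\mu$ to $[c_0,c_1]$. Let $\bar h(r)$ and $\bar s(r)$ be the values at $c(r)$ of the densities of $f_\#(h\mu)$ and $f_\#(|\nabla^Tf|^2\mu)$ with respect to $f_\#\mu$. Define
\[
q(r)=k\,r^{1-k}\int_0^r\bar h(t)\,t^{k-1}dt .
\]
The function $q$ is Lipschitz, $q(0+)=0$, and $k\bar h=q'+(k-1)q/r$. Hence
\begin{equation}\label{eq:amgm}
\bar h^k\ge q'\,(q/r)^{k-1}
\end{equation}
almost everywhere. Where $q'\ge0$ this is the inequality of arithmetic and geometric means, and elsewhere it is trivial. Also $q(r_1)>0$, because \eqref{eq:three} forces $\int_{\{f\le c_1\}}h\,d\mu>0$.

We claim that $\bar s\le q^2$ almost everywhere. Since $Q(c)\,dc$ is absolutely continuous, its density with respect to $f_\#\mu$ vanishes almost everywhere for the singular part of $f_\#\mu$, including the atoms. For the absolutely continuous part, the density is $Q/m'$. If $c=c(r)$ is not an atom, then
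\[
m(c)=\alpha\omega_kr^k,\qquad k\int_{\{f\le c\}}h\,d\mu=\alpha\sigma_{k-1}r^{k-1}q(r).
\]
So \eqref{eq:three} gives $P\ge\alpha\sigma_{k-1}r^{k-1}$ and $Q/m'\le Q^2/P^2\le q^2$. This proves the claim.

The function $(h,s)\mapsto h^k(\eps^2+s)^{-k/2}$ is convex on $[0,\infty)^2$. Indeed, for $a,b>0$ the function $x^ay^{-b}$ is convex on the positive quadrant when $a\ge b+1$, and $k\ge k/2+1$. This is the reason for our choice of $L_\eps$. We apply Jensen's inequality for the conditional expectation given $f$, then the claim, and then \eqref{eq:amgm}:
\begin{align*}
\int_OJ_\eps\,d\mu
&\ge\alpha\sigma_{k-1}\int_0^{r_1}\bar h^k\,L_\eps(\sqrt{\bar s})\,r^{k-1}dr\\
&\ge\alpha\sigma_{k-1}\int_0^{r_1}\bar h^k\,L_\eps(q)\,r^{k-1}dr\\
&\ge\alpha\sigma_{k-1}\int_0^{r_1}L_\eps(q)\,q^{k-1}q'\,dr
=\alpha\sigma_{k-1}\int_0^{q(r_1)}L_\eps(t)\,t^{k-1}dt .
\end{align*}
Now (2) follows from \eqref{eq:kernel}.
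\end{proof}

We apply this lemma twice. With the rough constant $\alpha_0$, it shows that the feet avoid any given null set.

\begin{lemma}\label{lem:lusin}
If $E_0\subset K$ and $\mu(E_0)=0$, then the good points whose foot lies in $E_0$ form a set of zero volume.
\end{lemma}

\begin{proof}
Let $O\supset E_0$ be open in $K$. By Lemmas \ref{lem:alpha0} and \ref{lem:symm}, each point $y$ in question satisfies $\liminf_{\eps\to0}\int_OJ_\eps\,d\mu\ge\alpha_0$. By Fatou's lemma and Proposition \ref{prop:upper}, these points form a set of outer volume at most $C\mu(O)/\alpha_0$. We can make $\mu(O)$ arbitrarily small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower} for $k\ge2$]
By facts (c) and (d), $\mu$-almost every $x_0\in K$ has the following property. For every rational $\eta\in(0,1)$, there are $\Pi$ and $\psi$ as in (d) with $\mu(U(x_0,r)-\Pi)=o(r^k)$. By Lemmas \ref{lem:alpha0} and \ref{lem:lusin}, almost every $y\in U(K,R)$ is good and has such a point as its foot.

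Fix such a point $y$, and put $E_c=\{f\le c\}$. By \eqref{eq:quad}, $E_c\subset U(x_0,C\sqrt{c-c_0})$. By Lemma \ref{lem:symm} (1) with $\alpha=\alpha_0$, we have $\mu(E_c)\ge\gamma(c-c_0)^{k/2}$. Therefore
\[
\mu(E_c-\Pi)=o(\mu(E_c))\qquad\text{as }c\downarrow c_0 .
\]
For almost every $c$, the current $\psi_\#(T\res E_c)$ is given by a compactly supported, integer valued function $g$ of bounded variation on $\R^k$. Since $\psi|_\Pi$ has an $\eta^{-1}$-Lipschitz inverse,
\[
\int|g|\ge\eta^k\mu(E_c\cap\Pi)-\mu(E_c-\Pi)=(\eta^k-o(1))\,\mu(E_c).
\]
The map $\psi$ is $1$-Lipschitz, and $|g|^{k/(k-1)}\ge|g|$. Hence the sharp Sobolev inequality in $\R^k$ gives
\[
\M(\partial(T\res E_c))\ge|Dg|(\R^k)\ge k\,\omega_k^{1/k}\Big(\int|g|\Big)^{(k-1)/k}.
\]
Since $\eta$ is arbitrary, the hypothesis of Lemma \ref{lem:symm} holds for every $\alpha<1$. Part (2) of that lemma completes the proof.
\end{proof}

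\begin{proof}[Proof of Theorem \ref{thm:HK}]
By Proposition \ref{prop:lower}, Fatou's lemma and Proposition \ref{prop:upper},
\[
\vol U(K,R)\le\liminf_{\eps\to0}\iint J_\eps\,d\mu\,dy\le V(\lambda,R)\,\M(T).\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:zero}, \ref{thm:one} and \ref{thm:local}}\label{sec:iso}

The next proposition is Almgren's variational step. We formulate it using the ordering from Ekeland's principle \cite{E}, so that we need not know in advance that the given cycle bounds.

\begin{proposition}\label{prop:fill}
Let $D\subset X$ be a convex retract. Let $\Phi$ be a convex $C^1$-function on $[0,M_0]$ with $\Phi(0)=0$ and $\Phi'>0$ on $(0,M_0]$. Suppose that
\[
\lambda\,\Phi'(\M(T))\ge1
\]
whenever $T$ is a $\lambda$-minimizing $k$-cycle (a loop, if $k=1$) supported in $D$ with $\M(T)\le M_0$. Then
\[
\Fill(T_0)\le\Phi(\M(T_0)),
\]
with fillings in $D$, for every $k$-cycle $T_0$ in $D$ with $\M(T_0)\le M_0$. If $k=1$, the same holds for loops.
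\end{proposition}

\begin{proof}
We first treat cycles with $k\ge2$ and loops. Fix $\eps>0$ and put $\Psi=(1+\eps)\Phi$. Let $\mathcal S$ be the set of all $T$ in $D$ with
\[
\M(T)\le\M(T_0),\qquad\F_D(T_0,T)\le\Psi(\M(T_0))-\Psi(\M(T)).
\]
It contains $T_0$. We claim that it has an element of least mass.

For currents, this follows from the compactness and closure theorems \cite[Theorems 5.2 and 8.5]{AK1} and the lower semicontinuity of mass. They are applied to a minimizing sequence and to the currents joining it to $T_0$.

For loops, parametrize a minimizing sequence $T_j$ with constant speed and pass to a uniform limit $T$. It suffices to show that $\F_D(T_j,T)\to0$. Divide $S^1$ into $N$ equal arcs, and join corresponding division points of $T_j$ and $T$ by geodesics in $D$. For large $j$, we obtain $N$ loops of length at most $C/N$. By Theorem \ref{thm:FMY}, each bounds a Lipschitz disc in $D$ of area at most $C'/N^2$. Hence $\limsup_j\F_D(T_j,T)\le C'/N$ for all large $N$, and the claim follows.

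Let $T\in\mathcal S$ have least mass. If $T'$ lies in $D$ and $\M(T')<\M(T)$, then $T'\notin\mathcal S$. The triangle inequality for $\F_D$ gives
\[
\Psi(\M(T))-\Psi(\M(T'))\le\F_D(T,T').
\]
Let $U$ be a neighborhood of $D$ with a $1$-Lipschitz retraction onto $D$. Applying the retraction, we obtain the same inequality for $T'$ in $U$, with $\F_U$ in place of $\F_D$.

Suppose that $\M(T)>0$. If $\M(T')<\M(T)$ and $\F_U(T,T')$ is small, then $\M(T')$ is close to $\M(T)$. By the mean value theorem, $T$ is $\lambda$-minimizing for every $\lambda>1/\Psi'(\M(T))$. This contradicts the hypothesis. Hence $T$ is the zero cycle or a constant loop, and $\Fill(T_0)\le\Psi(\M(T_0))$. Now let $\eps\to0$.

Finally, an integral $1$-cycle $T_0$ is a sum of countably many loops in its support, whose lengths add up to $\M(T_0)$ \cite{BDP}. Fill each loop by a disc and add the resulting currents. The conclusion follows because $\Phi$ is superadditive.
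\end{proof}

For $\theta>0$, let $\Phi_\theta(M)$ be the right hand side of \eqref{eq:main} with $\M(T)=M$. It is convex, and
\begin{equation}\label{eq:profile}
\Phi_\theta'(M)=\rho/k\qquad\text{when }M=\theta\sigma_k\rho^k .
\end{equation}
We shall also use the elementary identity
\begin{equation}\label{eq:beta}
\int_{S^{n-k-1}}\langle e,\nu\rangle_+^k\,d\nu=\frac{\sigma_{n-1}}{\sigma_k}.
\end{equation}
It is obtained by decomposing $S^{n-1}\subset\R^{k+1}\times\R^{n-k-1}$ into orbits of $O(k+1)$.

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Take $\kappa=0$. By \eqref{eq:beta},
\[
\lim_{R\to\infty}R^{-n}V(\lambda,R)=(\lambda/k)^k\,\omega_n/\sigma_k .
\]
Let $T$ be $\lambda$-minimizing, with mass $\theta\sigma_k\rho^k$. Dividing the inequality of Theorem \ref{thm:HK} by $\omega_nR^n$ and letting $R\to\infty$, we get $\theta\le\theta(\lambda\rho/k)^k$. By \eqref{eq:profile}, this means $\lambda\Phi_\theta'(\M(T))\ge1$. Every compact subset of $X$ lies in a convex retract, so Proposition \ref{prop:fill} proves the theorem.
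\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Take $\kappa=1$. Consider a round $k$-sphere of spherical radius $\rho<\pi/2$ in $S^n$. Its normal exponential map has Jacobian
\[
(\cos r+\cot\rho\,\langle e,\nu\rangle\sin r)^k\sin^{n-k-1}r .
\]
Each normal geodesic minimizes the distance to the sphere exactly up to the unique zero in $(0,\pi)$ of the first factor. Therefore
\[
V(k\cot\rho,\pi)=\frac{\sigma_n}{\sigma_k\sin^k\rho}.
\]
By Theorem \ref{thm:HK} with $R=\pi$, a $(k\cot\rho)$-minimizing cycle or loop in $X$ has mass at least $\theta\sigma_k\sin^k\rho$. Equivalently, if $T$ is $\lambda$-minimizing and has mass $\theta\sigma_k\sin^k\rho$, then $\lambda\ge k\cot\rho$.

Define $\Phi$ by $\Phi(\theta\sigma_k\sin^k\rho)=\theta\sigma_k\int_0^\rho\sin^kt\,dt$. Its derivative at this point is $(\tan\rho)/k$, which increases with $\rho$. Hence Proposition \ref{prop:fill} applies with $D=X$ and any $M_0<\theta\sigma_k$.
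\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $v(R)=\sigma_{n-1}\int_0^R\sn^{n-1}r\,dr$, and fix $\theta'\in(\theta,\Theta(p))$. Choose a small $R>0$, and then a small convex retract $D$ which is a neighborhood of $p$, such that $\vol U(x,R)\ge\theta'v(R)$ for all $x\in D$. By \eqref{eq:beta},
\[
\lim_{\rho\to0}\sigma_k\rho^k\,V(k/\rho,R)=v(R).
\]
Suppose that $T$ in $D$ has mass $\theta\sigma_k\rho^k$ and is $\lambda$-minimizing with $\lambda<k/\rho$. Then it is also $(k/\rho)$-minimizing, and Theorem \ref{thm:HK} gives
\[
\theta'v(R)\le\theta\sigma_k\rho^k\,V(k/\rho,R).
\]
This is impossible for small $\rho$. Thus Proposition \ref{prop:fill} applies with $\Phi=\Phi_\theta$ and a small $M_0=\delta$.
\end{proof}

\section{Proof of applications}\label{sec:appl}

\subsection{Plateau problem}

\begin{proof}[Proof of Corollary \ref{cor:plateau}]
By Theorem \ref{thm:zero}, $\Fill(T)$ is finite. Choose a compact set $D\supset\spt T$ which is a $1$-Lipschitz retract of $X$. A minimizing sequence of fillings may be taken in $D$, and the compactness and closure theorems give a minimizer $W$.

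Put $m(s)=\|W\|(U(p,s))>0$. For almost every $s<r$, the current $W\res U(p,s)$ is minimizing, and its boundary has mass at most $m'(s)$. By Theorem \ref{thm:zero}, $m\le\Phi_\theta(m')$, that is,
\[
\big(m^{1/(k+1)}\big)'\ge\Big(\frac{\theta\sigma_k}{k+1}\Big)^{1/(k+1)}=(\theta\omega_{k+1})^{1/(k+1)}.
\]
Integration gives the lower bound.
\end{proof}

For minimal discs we use the following result.

\begin{theorem}[{\cite[Theorem 8.2]{LW}}]\label{thm:LW}
Let $D$ be a complete metric space. Suppose that, for some $C,l_0>0$, every loop of length $l<l_0$ in $D$ bounds a Sobolev disc of area at most $Cl^2$. Then every minimal disc in $D$ is locally H\"older continuous with exponent $1/(4\pi C)$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:holder}]
Choose $\theta$ with $\alpha<\theta<\Theta(u(z))$, and let $D$ be the neighborhood of $u(z)$ given by Theorem \ref{thm:local} for loops. Then $D$ satisfies the hypothesis of Theorem \ref{thm:LW} with $C=1/(4\pi\alpha)$. The restriction of $u$ to a small disc around $z$ is a minimal disc in $D$, so it is $\alpha$-H\"older near $z$. The last assertion is shown in Section \ref{sec:sharp}.
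\end{proof}

\subsection{Collapsed spaces}

\begin{proof}[Proof of Corollary \ref{cor:collapse}]
Take $\kappa=-1$. There is $C=C(n,R)$ such that $\sigma_k\rho^kV(k/\rho,R)\le C$ for all $\rho\le1$ and all $k$. Put $\theta=\vol X/2C$. Suppose that a cycle or loop as in Theorem \ref{thm:HK} has mass $\theta\sigma_k\rho^k$ with $\rho\le1$ and is $(k/\rho)$-minimizing. That theorem then gives $\vol X\le C\theta=\vol X/2$, a contradiction. Hence Proposition \ref{prop:fill} applies with $D=X$, $\Phi=\Phi_\theta$ and $M_0=\theta\sigma_k$.
\end{proof}

\section{A note on optimality}\label{sec:sharp}

Given $\theta\in(0,1]$, let $S$ be the round $k$-sphere of radius $\theta^{1/k}$, and let $C(S)$ be the Euclidean cone over it.

The space $X=C(S)\times\R^{n-k-1}$ is nonnegatively curved. Its asymptotic volume ratio and its density at the vertex are both $\theta$. Let $T$ be the boundary of the ball of radius $\rho$ around the vertex in $C(S)\times\{0\}$. The projection to $C(S)$ is $1$-Lipschitz, and by the constancy theorem it maps every filling of $T$ to this ball. Hence
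\[
\M(T)=\theta\sigma_k\rho^k,\qquad\Fill(T)=\frac{\theta\sigma_k\rho^{k+1}}{k+1}.
\]
Thus equality holds in Theorem \ref{thm:zero} and in both estimates of Corollary \ref{cor:plateau}. Letting $\rho\to0$ shows that $\Theta(p)$ cannot be replaced by a larger number in Theorem \ref{thm:local}.

For $k=1$, the rotationally symmetric conformal parametrization $u$ of this ball is a minimal disc with $|u(0)u(z)|=\rho|z|^\theta$. It is not $\alpha$-H\"older at $0$ for any $\alpha>\theta=\Theta(u(0))$ (cf. \cite[\S8]{LW}). This completes the proof of Corollary \ref{cor:holder}.

Finally, the spherical join $X=S^{n-k-1}*S$ has curvature $\ge1$ and volume $\theta\sigma_n$. The quotient by $O(n-k)$ gives a $1$-Lipschitz retraction onto $\{e\}*S$. Let $T$ be the boundary of the ball of radius $\rho<\pi/2$ around $e$ in $\{e\}*S$. As before, this ball is a filling of least mass, and equality holds in Theorem \ref{thm:one}. The restriction $\rho<\pi/2$ cannot be dropped. For odd $k<n$, the cycle $\R P^k\subset\R P^n$ has mass $\sigma_k/2=\theta\sigma_k$ and does not bound.

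\end{document}
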